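\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=27mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\JL}{JL}
\DeclareMathOperator{\rec}{rec}
\newcommand{\oo}{\mathfrak o}
\newcommand{\hh}{\mathfrak h}
\newcommand{\HH}{\mathbf H}
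\newcommand{\BB}{\mathbb B}
\newcommand{\UU}{\mathbb U}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sB}{\mathscr B}
\newcommand{\RG}{R\Gamma}

\title{Geometric reduction to depth zero for the cohomology of the Lubin-Tate tower in the tame case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We cut the infinite-level Lubin-Tate space for $\GL_n$ into residue classes and compute the tame part of the \'etale cohomology of each class. We deduce that every tame block of the cohomology complex of the tower is induced from the depth zero part of the tower for a twisted Levi subgroup. The isomorphism is equivariant, holds in the derived category with torsion coefficients, and includes the non-supercuspidal part. When the residue characteristic does not divide $n$, it accounts for the whole complex.
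\end{abstract}

\section{Introduction}
Fix a non-archimedean local field $K$ of residue characteristic $p$ and an integer $n\geq1$. We put $G=\GL_n(K)$, and write $D$ for the central division algebra of invariant $1/n$ and $W_K$ for the Weil group. The group $G\times D^\times\times W_K$ acts on the infinite-level Lubin-Tate space $M$. The supercuspidal part of the $l$-adic cohomology of $M$ is described by the local Langlands and local Jacquet-Langlands correspondences \cite{Boy99,HT}. For $p$-adic fields, Boyer determined the remaining part and proved the absence of torsion \cite{Boy09,Boy23}. All these proofs are global. We are concerned with the way in which the cohomology arises from the geometry of $M$ itself.

In depth zero this is well understood. Yoshida \cite{Yos} related the supercuspidal part to Deligne-Lusztig varieties, and Wang \cite{Wan} used these varieties to compute the cohomology of the first Drinfeld covering in every degree and with integral coefficients. In positive depth, the known method is to find an affinoid around a CM point and to compute its reduction. This was done by Boyarchenko and Weinstein \cite{BW} for unramified extensions, and by Imai and Tsushima \cite{IT} and Tokimoto \cite{Tok} for totally tamely ramified ones. Onishi \cite{Oni} recently treated composites of the two. Together with a criterion of Mieda \cite{Mie}, these results exhibit, in the middle degree and with $\overline{\mathbb Q}_l$-coefficients, supercuspidal representations whose Howe factorization has a single step. Takaya \cite{Tak} obtained inclusions of this kind for unramified CM points on other local Shimura varieties.

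Our aim is to determine the whole cohomology complex in the tame case, by reducing it to depth zero. Compared with the main theorem of \cite{Oni}, we allow every tame extension of degree dividing $n$, Howe factorizations of any length, all cohomological degrees, all representations in a block, and torsion coefficients for every prime $l\neq p$. The reduction is proved by local methods.

\paragraph{Outline of the paper and main results.}
In Section~\ref{sec:group}, we recall the notion of a tame datum $\Theta$. It consists of a tame extension $E/K$ of degree $n/n'$ and a character of $U_E^1$ with a Howe factorization. Put $G_E=\GL_{n'}(E)$. For each point $y$ of the building of $G_E$, the datum gives an irreducible representation $\eta_y$ of the pro-$p$ radical $P_y$ of the parahoric subgroup of $G$ at $y$. It also gives an exact functor $\cJ$, which projects onto a direct factor $\Rep^\Theta(G)$ of the category of smooth representations and identifies this factor with the depth zero representations of $G_E$. These factors are the tame blocks.

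In Section~\ref{sec:class}, we attach to each geometric point $x$ of $M$ a point $y(x)$ of the building and an open subspace $\cU_x$, its residue class. The class $\cU_x$ is stable under $P_{y(x)}\times U_D^1$. We denote by $M_E\subset M$ the Lubin-Tate space for $G_E$, by $D_E$ the centralizer of $E$ in $D$, and by $\Sigma_E=M_E/U^1_{D_E}$ the first Drinfeld covering. The coefficient ring $\Lambda$ is any Artinian quotient of a sufficiently large $l$-adic ring $\oo$. The following result is stated in Section~\ref{sec:main}.

\begin{thm}[Theorem~\ref{thm:main}]
For a tame datum $\Theta$, there exist a representation $\kappa$ of $D_E^\times U_D^1$, whose restriction $\rho$ to $U_D^1$ is irreducible, and a character $\chi$ of $W_E$ with the following properties.
\begin{enumerate}
\item For every geometric point $x$ of $M_E$, the $\eta_{y(x)}$-isotypic part of $H^i_c(\cU_x,\Lambda)$ is $\eta_{y(x)}\boxtimes\rho$ if $i=n+n'-2$, and is zero otherwise.
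\item In the derived category of smooth representations of $G_E\times D^\times\times W_K$, we have
\[
\cJ\RG_c(M,\Lambda)\cong\Ind_{D_E^\times U_D^1\times W_E}^{D^\times\times W_K}\bigl((\kappa\boxtimes\chi)\otimes\RG_c(\Sigma_E,\Lambda)\bigr)[n'-n].
\]
\end{enumerate}
If $p\nmid n$, these pieces exhaust the cohomology of all residue classes, up to translation, and of $M$.
\end{thm}

Taking the supercuspidal part of (ii) realizes both correspondences for all essentially tame representations (Corollary~\ref{cor:main}). The representations of \cite{Oni} belong to the case where $n'=1$ and the datum has one step. We do not treat the blocks with wildly ramified $E/K$, which exist only when $p\mid n$.

Section~\ref{sec:rep} contains the representation theory. The intertwining arguments there go back to Howe \cite{How}, Bushnell and Kutzko \cite{BK} and Yu \cite{Yu}. Equivalences with depth zero categories are due to Chinello \cite{Chi} and to Dat and Fintzen \cite{DF}. Our construction of $\cJ$ by a coefficient system follows the idea of \cite{BS,DF}. We give proofs because we need a precise form of these results for all $p$.

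In Section~\ref{sec:geom}, we describe $\cU_x$ by means of a Gauss valuation on the Fargues-Fontaine curve. In Section~\ref{sec:coh}, we compute its cohomology without writing down a reduction. We study $(\cU_x\times\cU_x)/U_D^1$ instead, as in the proof of the orthogonality relations of Deligne and Lusztig \cite{DL}, and discard most of this space by letting a connected group act, as in \cite{Lus}. Finally, in Section~\ref{sec:prf}, we show that the answer forms a local system as $x$ moves in $M_E$. This local system descends to a projective space and is therefore constant, which leads to (ii).

\medbreak\noindent{\bfseries Notation.}\quad
We write $\F_q$ for the residue field of $K$, $\varpi$ for a uniformizer, $C$ for a completed algebraic closure, and $v$ for the valuation with $v(\varpi)=1$. The leading term of an element is its class in the associated graded object. We fix a prime $l\neq p$ and the ring of integers $\oo$ of a finite extension of $W(\overline\F_l)[1/l]$, large enough for Proposition~\ref{prop:W}. The letter $\Lambda$ denotes a nonzero Artinian quotient of $\oo$. An irreducible representation of a pro-$p$ group is identified with its model over $\oo$ and with the reductions of that model. Isotypic parts are denoted by square brackets. We fix a character $\psi\colon K\to\oo^\times$ which is trivial on $\varpi\OO_K$ but not on $\OO_K$.

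Spaces are diamonds over $C$, and we use the formalism of \cite{Sch}. Equivariant sheaves are sheaves on quotient stacks. Our spaces are partially proper and our sheaves are overconvergent, so stalks can be computed at geometric points of rank one. Inequalities defining a subspace are imposed at rank one points; thus a closed disc is proper. When working at a geometric point, we enlarge $C$ so that the point is rational and $v(C^\times)=\mathbb R$.

\section{Notation on groups}\label{sec:group}
\subsection{Norms}
A norm on a finite-dimensional $K$-vector space $W$ is a function of the form $v(\sum a_\alpha e_\alpha)=\min(v(a_\alpha)+v(e_\alpha))$ for some basis $(e_\alpha)$. If $R$ is a commutative $K$-algebra with a multiplicative filtration $R_{\geq a}$ $(a\in\mathbb R)$ extending that of $K$, we give $W\otimes R$ the tensor product filtration. The subscript $>a$ denotes the union of the steps $\geq b$ for $b>a$.

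Put $V=K^n$ and $A=\End_K(V)$. The building $\sB$ of $G$ is the set of norms on $V$ up to additive constants. A point $y\in\sB$ defines an operator norm on $A$, and we put $P_y=1+A_{>0}$. We add or omit the subscript $y$ as convenient. We write $y\leq y'$ if $y$ lies in the closure of the facet of $y'$; then $P_y\subset P_{y'}$. The lattices $A_{>a}$ and $A_{\geq-a}$ are dual under $\psi(\tr XY)$. For $c\in A$, we put $\psi_c(h)=\psi(\tr c(h-1))$.

\subsection{Subgroups of $\GL_n(K)$}
\begin{defn}
A \emph{tame datum} $\Theta$ consists of tame extensions $K=E_0\subset E_1\subset\dots\subset E_t=E$ in $C$, an $E$-vector space structure on $V$, characters $\phi_i$ of $U^1_{E_i}$ and elements $\beta_i\in E_i$ $(1\leq i\leq t)$. Putting $r_i=-v(\beta_i)$, we require that
\begin{itemize}
\item $r_1>\dots>r_t>0$;
\item $\phi_i(1+z)=\psi(\tr_{E_i/K}\beta_iz)$ for $v(z)>r_i/2$;
\item $v(\tau\beta_i-\tau'\beta_i)=-r_i$ for distinct $E_{i-1}$-embeddings $\tau,\tau'\colon E_i\to C$.
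\end{itemize}
We allow $t=0$ and $E_i=E_{i-1}$. We put $r_0=\infty$ and $n'=\dim_EV$.
\end{defn}

Put $A_i=\End_{E_i}(V)$ and $G_{E_i}=A_i^\times$, and let $\sB_E\subset\sB$ be the building of $G_E$. Let $A^i$ be the orthogonal complement of $A_i$ in $A_{i-1}$ for the trace form, and let $\pr_i\colon A\to A_i$ be the orthogonal projection, which is a map of $A_i$-bimodules.

Let $y\in\sB_E$. By tameness, the decomposition $V_C=\bigoplus_\tau V_\tau$ into eigenspaces for $E$ is orthogonal for the norm. Hence so is $A=A^1\oplus\dots\oplus A^t\oplus A_t$. The last condition in the definition gives
\begin{equation}\label{eq:ad}
v(bX-Xb')=v(X)-r_i\qquad\bigl(X\in A^i,\ b,b'\in\beta_i+(A_i)_{>-r_i}\bigr).
\end{equation}
Given an embedding $\tau$ of $E$, by default the inclusion, we write $V_i\subset V_C$ for the eigenspace of $\tau|_{E_i}$. We write $V^i$ for the sum of the other $E_i$-eigenspaces in $V_{i-1}$.

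For $0\leq m<r_t$, put $a_i=\max(m,r_i/2)$ and $s_i=r_i-a_i$, and define
\[
\hh^m(R)=(A_t\otimes R)_{>m}\oplus\bigoplus_{i=1}^t(A^i\otimes R)_{>a_i},\qquad \HH^m(R)=1+\hh^m(R),\qquad H^m=\HH^m(K).
\]
Since $a_1\geq\dots\geq a_t\geq m$, the module $\hh^m(R)$ is closed under multiplication. The kernel of $\pr_i$ on it has valuation $>r_i/2$. Therefore
\[
\delta_i(h)={\det}_{E_i}(\pr_ih)\bmod(E_i\otimes R)_{>r_i}
\]
is multiplicative on $\HH^m(R)$, and $\theta=\prod_i\phi_i\circ\delta_i$ is a character of $H^m$.

We omit $m$ when it is zero. We write $\HH_i^m$, $H_i^m$ and $\theta_i$ for the objects attached to the first $i$ steps of $\Theta$; thus $H_0=P_y$. The symbol $\mu^-$ denotes a number slightly smaller than $\mu$, so that $H^{\mu^-}=H\cap(1+A_{\geq\mu})$. Expanding the determinants to first order, we obtain
\begin{equation}\label{eq:lin}
\theta=\theta_{i-1}\psi_{b_i}\ \text{ on }H_{i-1}^{r_i/2},\qquad\text{where }b_i=\beta_i+\dots+\beta_t.
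\end{equation}

\begin{lem}\label{lem:norm}
Let $g=1+X$ be invertible, with $X\in(A^i\otimes R)_{\geq s_i}$. Conjugation by $g$ preserves $\HH^m(R)$, the map $\pr_i$ on it modulo valuation $>r_i$, and all the $\delta_j$.
\end{lem}
\begin{proof}
As $g\in A_{i-1}\otimes R$, conjugation preserves $\delta_j$ and the filtration of $A^j\otimes R$ for $j<i$. For $Y\in\hh^m(R)\cap(A_{i-1}\otimes R)$, we have $gYg^{-1}-Y=[X,Y]-[X,Y]Xg^{-1}$. This has valuation $>s_i+m\geq a_i$. The second term has valuation $>2s_i+m\geq r_i$. Only the $A^i$-component of $Y$ contributes to $\pr_i[X,Y]$, which therefore has valuation $>s_i+a_i=r_i$.
\end{proof}

\subsection{Representations of $\GL_n(K)$}
The next three propositions are proved in Section~\ref{sec:rep}.

\begin{prop}\label{prop:eta}
Let $y,y'\in\sB_E$.
\begin{enumerate}
\item $\Ind_{H_y}^{P_y}\theta$ is a multiple of an irreducible representation $\eta_y$, which depends only on the facet of $y$.
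\item $\Hom_{P_y\cap gP_{y'}g^{-1}}(\eta_y,{}^g\eta_{y'})$ has rank one if $g\in P_yG_EP_{y'}$, and is zero otherwise.
\item Put $P_{E,y}=P_y\cap G_E$. If $y\leq y'$, then $\eta_y$ occurs once in $\eta_{y'}$, and $\eta_{y'}$ is induced from the representation of $P_{E,y'}P_y$ on $\eta_{y'}[\eta_y]$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:W}
If $\oo$ is large enough, there is a $G_E$-equivariant sheaf $\cW$ of $\oo$-modules on $\sB_E$, constant on facets, with an action of $P_y$ on each stalk $\cW_y$, such that:
\begin{itemize}
\item $\cW_y\cong\eta_y$, and for $y\leq y'$ the map $\cW_y\to\cW_{y'}$ is a $P_y$-equivariant split injection;
\item the maps $g\colon\cW_y\to\cW_{gy}$ are compatible with conjugation $P_y\to P_{gy}$;
\item the two actions of $P_{E,y}$ on $\cW_y$ agree, and $\varpi$ acts trivially.
\end{itemize}
\end{prop}

We fix $\cW$. For a smooth representation $\pi$ of $G$ over an $\oo$-algebra, the modules $\Gamma_y=\Hom_{P_y}(\cW_y,\pi)$ form a $G_E$-equivariant coefficient system on $\sB_E$. We put $\cJ(\pi)=H_0(\sB_E,\Gamma)$. By Proposition~\ref{prop:eta} (iii), we have $\Gamma_{y'}=\Gamma_y^{P_{E,y'}}$ for $y\leq y'$. A theorem of Wang \cite[Th\'eor\`eme B]{Wan}, extended in \cite{Lan}, says that an equivariant coefficient system with this property is recovered by taking invariants in its $H_0$. Thus
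\begin{equation}\label{eq:J}
\cJ(\pi)^{P_{E,y}}=\Hom_{P_y}(\cW_y,\pi).
\end{equation}
In particular, $\cJ$ is exact and commutes with colimits.

Put $\cP_y=\oo[G]\otimes_{\oo[P_y]}\cW_y$ and $\cP^0_y=\oo[G_E/P_{E,y}]$. Using the natural surjections and right translations, we regard these as $G_E$-equivariant sheaves on $\sB_E$. The inclusion $\iota\colon\cW_y\to\cP_y$ defines, by \eqref{eq:J}, a map $\cP_y^0\to\cJ(\cP_y)$ compatible with these structures. Let $\Rep^\Theta(G)$ be the category of quotients of sums of the $\cP_y$.

\begin{prop}\label{prop:J}
The map $\cP_y^0\to\cJ(\cP_y)$ is an isomorphism. The category $\Rep^\Theta(G)$ is a direct factor of the category of smooth representations, and $\cJ$ is the projection onto it followed by an equivalence with the category of depth zero representations of $G_E$.
\end{prop}

\section{Residue classes of the Lubin-Tate space}\label{sec:class}
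We use the following description of the tower \cite{SW,Wei,FS}. Let $\infty$ be the point of the Fargues-Fontaine curve given by $C$, and put $\mathcal E=\OO(1/n)$. The space $M$ classifies injections $x\colon V\otimes\OO\to\mathcal E$ whose cokernel is a line bundle on $\infty$. An element $(g,d)\in G\times D^\times$ acts by $x\mapsto dxg^{-1}$. The kernel of $x$ at $\infty$ is a line $\lambda(x)\subset V_C$. The map $\lambda$ makes $M$ a $D^\times$-torsor over the Drinfeld space $\Omega\subset\PP(V_C)$, the space of lines contained in no rational hyperplane. The Gross-Hopkins period map makes $M$ a $G$-torsor over $\PP^{n-1}$.

Let $e$ generate a line in $\Omega$. The function $w\mapsto v(w(e))$ is a norm on $V^*$. We give $V$ the dual norm, so that $v(e)=0$. This defines the usual continuous map $y\colon\Omega\to\sB$. The \emph{residue disc} of $\langle e\rangle$ is
\[
\Delta=\{\langle e'\rangle\mid v(e'-e)>0\}.
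\]
It is an open polydisc of dimension $n-1$ in $\Omega$. The map $y$ is constant on it, and it is stable under $P_y$. The residue discs partition the geometric points of $\Omega$.

The space $\Sigma=M/U_D^1$ is a disjoint union of $\F_{q^n}^\times$-torsors over $\Omega$. Hence it splits over every residue disc.

\begin{defn}
Let $x$ be a geometric point of $M$, and let $\Delta_x$ be the residue disc of $\lambda(x)$. The \emph{residue class} $\cU_x$ is the inverse image in $M$ of the sheet of $\Sigma|_{\Delta_x}$ through $x$. It is a $U_D^1$-torsor over $\Delta_x$. We write $y(x)=y(\lambda(x))$, and $x\sim x'$ if $x'\in\cU_x$.
\end{defn}

We will see in Proposition~\ref{prop:class} that $\sim$ is an open equivalence relation and that $P_{y(x)}$ stabilizes $\cU_x$. We use the same notation for points of $\Sigma$.

Given a tame datum, we identify $\mathcal E$ with the direct image of $\OO(1/n')$ from the curve for $E$. The $E$-linear $x$ with $\lambda(x)\subset V_t$ form the Lubin-Tate space $M_E$ of height $n'$ for $E$. It is stable under $G_E\times D_E^\times\times W_E$ and lies over $\Omega_E=\Omega\cap\PP(V_t)$. We put $\Sigma_E=M_E/U^1_{D_E}\subset\Sigma$. The residue discs and classes for $E$ are the nonempty intersections of those for $K$ with $\Omega_E$ and $M_E$.

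\section{Main Theorem}\label{sec:main}
\begin{thm}\label{thm:main}
For every tame datum $\Theta$, there exist a smooth representation $\kappa$ of $D_E^\times U_D^1$ on a finite free $\oo$-module, whose restriction $\rho$ to $U_D^1$ is irreducible, and a smooth character $\chi\colon W_E\to\oo^\times$ such that the following hold.
\begin{enumerate}
\item Let $x$ be a geometric point of $M_E$, and put $y=y(x)$. Then
\[
H^i_c(\cU_x,\Lambda)[\eta_y]=H^i_c(\cU_x,\Lambda)[\rho]\cong
\begin{cases}\eta_y\boxtimes\rho&\text{if }i=n+n'-2,\\0&\text{otherwise.}\end{cases}
\]
\item There is an isomorphism
\[
\cJ\RG_c(M,\Lambda)\cong\Ind_{D_E^\times U_D^1\times W_E}^{D^\times\times W_K}\bigl((\kappa\boxtimes\chi)\otimes\RG_c(\Sigma_E,\Lambda)\bigr)[n'-n]
\]
in the derived category of smooth representations of $G_E\times D^\times\times W_K$, compatible with change of $\Lambda$.
\end{enumerate}
If $p\nmid n$, then we also have:
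\begin{enumerate}
\setcounter{enumi}{2}
\item For every geometric point $x$ of $M$, every nonzero $P_{y(x)}$-isotypic part of $H^*_c(\cU_x,\Lambda)$ is a $G\times D^\times$-translate of a part as in \textup{(i)}, for some $\Theta$. The complex $\RG_c(M,\Lambda)$ is the direct sum of its components in the distinct factors $\Rep^\Theta(G)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
Let $\Theta$ be a tame datum.
\begin{enumerate}
\item For every $i$, we have
\[
\cJ H^i_c(M/\varpi^{\mathbb Z},\oo)\cong\Ind_{D_E^\times U_D^1\times W_E}^{D^\times\times W_K}\bigl((\kappa\boxtimes\chi)\otimes H_c^{i-n+n'}(\Sigma_E/\varpi^{\mathbb Z},\oo)\bigr).
\]
\item Let $\pi\in\Rep^\Theta(G)$ be irreducible and supercuspidal, with coefficients in an algebraic closure of $\oo[1/l]$. Then $\pi_0=\cJ(\pi)$ is irreducible and supercuspidal of depth zero, and
\begin{align*}
\JL(\pi^\vee)&\cong\Ind_{D_E^\times U_D^1}^{D^\times}\bigl(\kappa\otimes\JL(\pi_0^\vee)\bigr),\\
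\rec_K(\pi^\vee)&\cong\Ind_{W_E}^{W_K}\bigl(\chi\otimes\rec_E(\pi_0^\vee)\bigr)\Bigl(\frac{n-n'}2\Bigr).
\end{align*}
\end{enumerate}
\end{cor}

In (ii), $\JL$ and $\rec$ are the Jacquet-Langlands and Langlands correspondences. Only this assertion uses non-abelian Lubin-Tate theory.

\begin{rem}
Every essentially tame supercuspidal representation lies in some $\Rep^\Theta(G)$ \cite{How,BH}. In the notation of \cite{Oni}, take $t=1$ and $E=L$, and let $\beta_1$ have the same leading term as $-\widetilde\lambda\varphi_L^{-m}$. The regularity condition there and the condition $\gcd(m,e)=1$ give our condition on $\beta_1$. In this case $\pi_0$ is a character of $L^\times$, and Corollary~\ref{cor:main} (ii) gives the correspondences for the representations of \cite[Section 4]{Oni}, with a residue class in place of the reduction of an affinoid. Our method gives neither equations for such a reduction nor character formulas for $\kappa$ and $\chi$.
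\end{rem}

\begin{rem}
Suppose that $K$ has characteristic zero and $p\nmid n$. By \cite[Th\'eor\`eme A]{Wan}, the integral cohomology of $\Sigma_E/\varpi^{\mathbb Z}$ is torsion-free. Theorem~\ref{thm:main} (iii) and Corollary~\ref{cor:main} (i) thus recover the main theorem of \cite{Boy23} in this case, without automorphic forms.
\end{rem}

\section{Representation theory}\label{sec:rep}
\subsection{Intertwining}
\begin{lem}\label{lem:conj}
Let $b\in\beta_i+(A_i)_{>-r_i}$ and $a>-r_i$. Every element of $b+(A_{i-1})_{\geq a}$ is conjugate under $1+(A_{i-1})_{\geq a+r_i}$ to an element of $b+(A_i)_{\geq a}$.
\end{lem}
\begin{proof}
Write the element as $b'+Y$ with $b'\in A_i$ and $Y\in A^i$. By \eqref{eq:ad}, there is $X\in A^i$ with $[X,b']=-Y$ and $v(X)=v(Y)+r_i$. Conjugation by $1+X$ turns the element into $b'$ plus a term of valuation $\geq v(Y)+a+r_i$. We repeat this and pass to the limit.
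\end{proof}

Put $S^m_y=1+\sum_i(A_{i-1})_{\geq s_i}\subset P_y$. This group is topologically generated by elements as in Lemma~\ref{lem:norm} and elements of $P_{E,y}$. Hence it normalizes $(H^m_y,\theta)$.

\begin{lem}\label{lem:int}
For $y,y'\in\sB_E$, the set of $g\in G$ such that $\theta={}^g\theta$ on $H^m_y\cap gH^m_{y'}g^{-1}$ is $S^m_yG_ES^m_{y'}$.
\end{lem}
\begin{proof}
The formula for $\theta$ is independent of $y$ and invariant under $G_E$, which gives one inclusion. For the other, suppose inductively that $g\in G_{E_{i-1}}$. On $G_{E_{i-1}}$, the formula for $\theta_{i-1}$ is invariant under conjugation. By \eqref{eq:lin} and duality, we obtain $z=gz'g^{-1}$ for some
\[
z\in b_i+(A_{i-1})_{y,\geq-a_i},\qquad z'\in b_i+(A_{i-1})_{y',\geq-a_i}.
\]
After changing $g$ in $S_y^mgS_{y'}^m\cap G_{E_{i-1}}$, we may assume by Lemma~\ref{lem:conj} that $z,z'\in A_i$. On the eigenspace of an embedding $\tau$ of $E_i$, all eigenvalues of $z$ and $z'$ have the same leading term as $\tau\beta_i$. These leading terms separate the embeddings with a given restriction to $E_{i-1}$. So $g$ preserves each eigenspace, and $g\in G_{E_i}$.
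\end{proof}

\begin{lem}\label{lem:next}
Let $0<m<r_t$. A representation of $P_y$ containing $\theta|_{H^m}$ contains $\theta\psi_c|_{H^{m^-}}$ for some $c\in(A_t)_{\geq-m}$.
\end{lem}
\begin{proof}
It contains such a character with $v(c)\geq-m$ and $c\in A_t\oplus\bigoplus_{r_i<2m}A^i$. If $r_i<2m$, then $H^{m^-}=H_{i-1}^{m^-}$ is normalized by $1+X$ for $X\in(A^i)_{\geq r_i-m}$. By \eqref{eq:lin}, conjugation by $1+X$ multiplies $\theta\psi_c$ by $\psi_{[\beta_i,X]}$. By \eqref{eq:ad}, we can remove the $A^i$-component of $c$ in this way.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:eta}]
Put $J_y=P_{E,y}S^0_y$. Then $J_y/H_y=\bigoplus_i(A^i)_{\geq r_i/2}/(A^i)_{>r_i/2}$. The summands are orthogonal for the commutator pairing of $\theta$, by Lemma~\ref{lem:norm} for the truncated data. On the $i$-th summand the pairing is $\psi(\tr\beta_i[X,Y])$. By \eqref{eq:ad}, the lattices $(A^i)_{\geq r_i/2}$ and $(A^i)_{>r_i/2}$ are dual for this form, for every $y$. Thus $J_y$ has a unique irreducible representation $\zeta_y$ containing $\theta$.

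The same duality shows that the images of $J_y\cap H_{y'}$ and $J_y\cap J_{y'}$ in $J_y/H_y$ are orthogonal complements of each other. So the $\theta$-eigenspace of $J_y\cap H_{y'}$ in $\zeta_y$ is irreducible under $J_y\cap J_{y'}$. It is the unique irreducible representation of this group on which both $J_y\cap H_{y'}$ and $H_y\cap J_{y'}$ act by $\theta$. By symmetry, $\Hom_{J_y\cap J_{y'}}(\zeta_y,\zeta_{y'})$ has rank one. This also applies with $gy'$ in place of $y'$, for $g\in G_E$.

Applying $\pr_t$ to an equation $hg=g'h'$ with $h\in P_y$ and $h'\in P_{y'}$, we see that
\begin{equation}\label{eq:dc}
P_ygP_{y'}\cap G_E=P_{E,y}gP_{E,y'}\qquad(g\in G_E).
\end{equation}
Put $\eta_y=\Ind_{J_y}^{P_y}\zeta_y$. Lemma~\ref{lem:int}, \eqref{eq:dc} and Mackey's formula give (ii). Taking $g=1$ and $y,y'$ in one facet gives (i). If $y\leq y'$, then $P_{E,y'}$ normalizes $(P_y,\eta_y)$, and the intertwining of $\eta_y$ in $P_{y'}$ is $P_{E,y'}P_y$. Hence the induced representation in (iii) is irreducible, which proves (iii).
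\end{proof}

\subsection{Reduction to depth zero}
\begin{proof}[Proof of Proposition~\ref{prop:W}]
The split injections $\eta_y\to\eta_{y'}$ are unique up to $\oo^\times$. As $\sB_E$ is contractible, they can be chosen transitively. For the same reason the resulting system $\cW$ is unique up to isomorphism, and its automorphisms are scalars. Thus a central extension $\widetilde G_E$ of $G_E$ by $\oo^\times$ acts on $\cW$.

An element $h\in P_{E,y}$ has a unique lift $s(h)$ which acts on $\cW_y$ by $\eta_y(h)$. This lift does not depend on $y$, since the set of possible $y$ is convex. Hence $s$ commutes with conjugation. We must extend $s$ to a splitting of $\widetilde G_E$.

Let $T=(E^\times)^{n'}$ be the diagonal torus. We claim that lifts of elements of $(\OO_E^\times)^{n'}$ are central in the inverse image of $T$. For principal units this follows from the invariance of $s$. Let $z\in T$ have finite order prime to $p$, and choose a lift $\tilde z$. Let $\mathfrak c,\mathfrak c'$ be chambers in the apartment of $T$ with a common face $\mathfrak f$ of codimension one. Every coset in $P_{\mathfrak c}/P_{E,\mathfrak c}P_{\mathfrak f}$ fixed by $z^j$ has a fixed representative. By Proposition~\ref{prop:eta} (iii),
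\[
\tr(\tilde z^j;\cW_{\mathfrak c})=\#(P_{\mathfrak c}/P_{E,\mathfrak c}P_{\mathfrak f})^{z^j}\cdot\tr(\tilde z^j;\cW_{\mathfrak f}).
\]
The quotients for $\mathfrak c$ and $\mathfrak c'$ are $\F_q$-vector spaces, dual under the trace form, so they have equally many fixed points. Therefore $\det(\tilde z;\cW_{\mathfrak c})$ is the same for all chambers of the apartment. It follows that the commutator of $\tilde z$ with a lift of an element of $T$ is killed by the rank of $\cW_{\mathfrak c}$, which is a power of $p$. It is also killed by the order of $z$. This proves the claim.

Suppose $n'\geq2$. We use Steinberg's presentation of $\SL_{n'}(E)$ by elementary matrices $x_\alpha(a)$ \cite[\S6]{Ste}. Their lifts under $s$ satisfy the additivity and commutator relations, because a finite subset of a unipotent subgroup lies in some $P_{E,y}$. They satisfy the rank one conjugation relation, because $s$ is invariant. The remaining relations say that the symbols $c(a,b)=h_\alpha(a)h_\alpha(b)h_\alpha(ab)^{-1}$ are trivial, where
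\[
w_\alpha(a)=x_\alpha(a)x_{-\alpha}(-a^{-1})x_\alpha(a),\qquad h_\alpha(a)=w_\alpha(a)w_\alpha(1)^{-1}
\]
are formed from the lifts. An element $d\in T$ with $\alpha(d)=b$ conjugates $h_\alpha(a)$ to $h_\alpha(ab)h_\alpha(b)^{-1}$. Thus $c(a,b)$ is a commutator of lifts of elements of $T$. It is bimultiplicative, and by the claim it is trivial if $a$ or $b$ is a unit. The relations already verified imply $c(a,-a)=1$. Taking $a$ to be a uniformizer, we obtain $c=1$.

We have obtained a splitting over $\SL_{n'}(E)$. It is invariant under conjugation, since this group is perfect. It agrees with $s$, since $P_{E,\mathfrak c}\cap\SL_{n'}(E)$ is generated by its elementary matrices. For any $n'$, the claim shows that the inverse image of the first factor $E^\times$ of $T$ is abelian. After enlarging $\oo$, we extend $s$ from $U_E^1$ to this factor, and obtain a splitting over $G_E=\SL_{n'}(E)\rtimes E^\times$. Enlarging $\oo$ again and twisting by an unramified character, we make $\varpi$ act trivially.
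\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:J}]
Let $e_{y'}$ be the averaging operator of $P_{E,y'}$. By Proposition~\ref{prop:eta} (ii), \eqref{eq:J} and \eqref{eq:dc}, both $e_{y'}\cP^0_y$ and $e_{y'}\cJ(\cP_y)$ are sums of free modules of rank one indexed by $g\in P_{E,y'}\backslash G_E/P_{E,y}$. Replacing $y$ by $gy$, we are reduced to showing that $e_{y'}\iota$ is supported on $P_{y'}P_y$ and is nonzero modulo the maximal ideal of $\oo$.

We argue by induction on the number of facets met by the segment from $y$ to $y'$. Let $y''$ be a point of the segment in the last facet but one. The Iwahori decomposition gives $P_{y''}\subset P_{y'}P_y$, and similarly for $G_E$. Thus $e_{y'}\iota=e_{y'}e_{y''}\iota$. If $y'\leq y''$, this equals $e_{y''}\iota$ and we are done.

If $y''\leq y'$, it is the average of $he_{y''}\iota$ over $h\in P_{E,y'}$. This term is supported on $P_{y''}hP_y\subset P_{y'}P_y$. By \eqref{eq:dc}, the support is $P_{y''}P_y$ exactly when $h$ lies in the subgroup $P_{E,y''}(P_{E,y}\cap P_{E,y'})$, and this subgroup fixes $e_{y''}\iota$. So the component of the average on $P_{y''}P_y$ is a power of $p$ times $e_{y''}\iota$. This proves the first assertion.

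For barycentres $y$ of facets, the characters $(H_y,\theta)$ are simple characters in the sense of \cite{BK}, belonging to one endo-class; see \cite[\S2]{BH}. Over any $\mathbb Z[\mu_{p^\infty},1/p]$-algebra, the category of smooth representations of $G$ is a product of factors indexed by endo-parameters \cite{HKSS}, and $\Rep^\Theta(G)$ is the factor given by this endo-class. The functor $\cJ$ kills the other factors. It sends the finitely generated projective generators $\cP_y$ to the finitely generated projective generators $\cP_y^0$ of the depth zero category, and is fully faithful on them by \eqref{eq:J}. Hence it is an equivalence on $\Rep^\Theta(G)$.
\end{proof}

\section{Geometry of the residue classes}\label{sec:geom}
\subsection{Period sheaves}
We work with v-sheaves on perfectoid spaces over $C$, and existence statements are local. Choose $\varpi^\flat\in C^\flat$ with $(\varpi^\flat)^\sharp=\varpi$. Let $\mathcal R$ be the sheaf of functions on the circle $|\varpi|=|[\varpi^\flat]|$ in the usual covering of the Fargues-Fontaine curve. The point $\infty$ is cut out on this circle by $\xi=1-[\varpi^\flat]/\varpi$. At each geometric point, $\mathcal R$ carries the multiplicative Gauss valuation $v(\sum[c_i]\varpi^i)=\min(v(c_i)+i)$, and $v(\xi)=0$. Using Teichm\"uller lifts, we see that evaluation at $\infty$ gives $\mathcal R_{\geq a}/\xi=\OO_{\geq a}$.

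Let $\BB^+_{\geq a}$ be the $\xi$-adic completion of $\mathcal R_{\geq a}$, and put $\BB_{\geq a}=\BB^+_{\geq a}[1/\xi]$. Taking unions over $a$, we obtain filtered algebras $\BB^+\subset\BB$. The algebra $\BB^+$ is complete for the filtration. It is a filtered algebra over the maximal tame extension of $K$, because $\varpi^{1/j}=[(\varpi^\flat)^{1/j}](1-\xi)^{-1/j}$ for $p\nmid j$. Hence the eigenspace decompositions of Section~\ref{sec:group} lift to $\BB^+$. We always lift vectors and linear forms within their eigenspaces and with the same valuation.

Let $\BB_e\subset\BB$ be the sheaf of meromorphic functions on the curve with poles only at $\infty$, with the induced filtration. Let $\UU\subset\BB_e$ be the subsheaf of functions with at most a simple pole, and put $\res f=(\xi f)(\infty)$. The fundamental exact sequence says that $\res\colon\UU\to\OO$ is surjective with kernel $K$. For $f\in\BB$, the set $\BB_e\cap(f+\BB^+)$ is thus a $K$-torsor. We denote by $\LL_\psi(f)$ the rank one local system obtained from it by $\psi$. It is additive in $f$.

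\begin{lem}\label{lem:strict}
\begin{enumerate}
\item $\UU$ is a perfectoid open disc with a coordinate $T$, and $v$ is a continuous strictly decreasing function of $|T|$.
\item The sequence $0\to K_{\geq a}\to(\BB_e)_{\geq a}\to\BB_{\geq a}/\BB^+_{\geq a}\to0$ is exact for all $a$. In particular, $\BB_e\cap(\BB^++\BB_{>a})=K+(\BB_e)_{>a}$, and $\LL_\psi(f)$ is trivial for $f\in\BB^++\BB_{>0}$.
\item On the disc $\mathbb D=\{z\in\OO^\flat\mid v(z)\geq0\}$, we have $\RG(\mathbb D,\LL_\psi([z]/\xi))=0$.
\end{enumerate}
\end{lem}
\begin{proof}
We first use the Gauss valuation on $\BB_e$. By \cite[Proposition II.2.2]{FS}, the elements of $\UU$ are uniquely written as
\[
f=\mathbf t^{-1}\sum_{i\in\mathbb Z}[T^{q^{-i}}]\varpi^i,\qquad|T|<1,
\]
where $\mathbf t$ is a section of $\OO(1)$ vanishing at $\infty$. We have $v(f)+v(\mathbf t)=\min_i(q^{-i}v(T)+i)$, which gives (i).

Since $\mathbf t/\xi$ is a unit of $\mathcal R$, its value at $\infty$ has valuation $v(\mathbf t)$. Hence $v(\res f)=v(f)$, unless the minimum is attained twice and the two leading terms cancel. This happens for $f\in K^\times$, so the minimum is attained twice exactly when $v(f)\in\mathbb Z$. For each such value, cancellation allows $q-1$ leading terms of $T$, and all of them come from elements of $K$. Thus, as long as $v(\res f)>v(f)$, we can increase $v(f)$ by subtracting a constant. It follows that $\UU_{\geq a}\to\OO_{\geq a}$ is surjective. Multiplying by powers of an element of $\UU_{\geq0}$ with residue $1$ takes care of higher poles. This proves (ii) for the Gauss valuation, and (ii) implies that this valuation gives the induced filtration.

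On $\UU_{\geq0}$, the same formula shows that $\res f$ is congruent to $(\alpha(T_1^q-T_1))^\sharp$ modulo $\OO_{>0}$, for a unit $\alpha$ and a coordinate $T_1$ of this disc. So the sheaf in (iii) is attached to a nontrivial character of the Artin-Schreier covering $\alpha(T_1^q-T_1)=z$. The total space of this covering is a disc, which proves (iii).
\end{proof}

From now on, we keep in $\HH^m(\BB)$ and $\HH^m(\BB_e)$ only the elements whose determinant lies in $\BB^+$. They then form groups.

\begin{lem}\label{lem:fact}
Every $g\in\HH^m(\BB)$ can be written as $g=uk$ with $u\in\HH^m(\BB_e)$ and $k\in\HH^m(\BB^+)$. These factorizations form an $H^m$-torsor.
\end{lem}
\begin{proof}
Let $\nu$ be the norm on $A$ equal to $v-a_i$ on $A^i$ and to $v-m$ on $A_t$, with these summands orthogonal. It satisfies $\nu(XY)\geq\nu(X)+\nu(Y)$, and $\hh^m=\{\nu>0\}$. Suppose $\nu(g-1)\geq\epsilon>0$. By Lemma~\ref{lem:strict} (ii), we can write $g=1+b+c$ with $b\in A\otimes\BB_e$, $c\in A\otimes\BB^+$, $\nu(b)\geq\epsilon$ and $\nu(c)\geq j\epsilon$, where $j=1$. Then $g(1-c)=1+b-(b+c)c$ has a decomposition of the same kind with $j+1$ in place of $j$.

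Over a strictly totally disconnected base, we can repeat this indefinitely. The order of the pole does not increase, and Lemma~\ref{lem:strict} (ii) shows that the part of $\BB_e$ with bounded pole order is complete. So the process converges to a factorization. The last assertion follows from $\BB_e\cap\BB^+=K$.
\end{proof}

Let $c\in A_t$ satisfy $v(c)\geq-2m$ and $v(c)>-r_t$. Then $\omega=\theta\psi_c$ is a character of $H^m$. For $g\in\HH^m(\BB)$, let $\LL_\omega(g)$ be the local system obtained by $\omega$ from the torsor in the lemma. The character $\omega$ factors through the homomorphism
\[
\delta(h)=\bigl(\delta_1(h),\dots,\delta_t(h),\ \tr c(h-1)\bmod R_{>0}\bigr)
\]
from $\HH^m(R)$ to a commutative group $\mathbf T(R)$. By Lemma~\ref{lem:strict} (ii), we have $\mathbf T(\BB_e)\cap\mathbf T(\BB^+)=\mathbf T(K)$. So $\LL_\omega(g)$ is also obtained from the $\mathbf T(K)$-torsor of factorizations of $\delta(g)$. It therefore depends only on $\delta(g)$, and
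\begin{equation}\label{eq:mult}
\begin{aligned}
\LL_\omega(gg')&\cong\LL_\omega(g)\otimes\LL_\omega(g'),\\
\LL_\omega(g)&\cong\LL_\psi(\tr c(g-1))\quad\text{if }\delta_1(g)=\dots=\delta_t(g)=1.
\end{aligned}
\end{equation}

\subsection{Coordinates on a residue class}
We say that $g\in A\otimes\BB$ has its pole along a line $\lambda$ if $\xi g\in A\otimes\BB^+$ and $(\xi g)(\infty)$ has image in $\lambda$. Let $Z_\lambda(\HH^m)$ be the space of $u\in\HH^m(\BB_e)$ with pole along $\lambda$. By Lemma~\ref{lem:fact},
\begin{equation}\label{eq:Y}
Z_\lambda(\HH^m)/H^m=\{g\in\HH^m(\BB)\text{ with pole along }\lambda\}/\HH^m(\BB^+).
\end{equation}
The $\omega$-isotypic part of the cohomology of $Z_\lambda(\HH^m)$ is the cohomology of $\LL_\omega(g)$ on this quotient.

\begin{lem}\label{lem:coord}
Let $\lambda=\langle e\rangle\subset V_t$ with $v(e)=0$, and lift $e$ to $\BB^+$. Every class in \eqref{eq:Y} has a representative $1+e\otimes\varphi/\xi$, where $\varphi\in V^*\otimes\BB^+$ and $\varphi(e)=0$. The form $\varphi$ is unique modulo $\xi$. Thus \eqref{eq:Y} is an open polydisc of dimension $n-1$. All the $\delta_i$ are trivial on these representatives.
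\end{lem}
\begin{proof}
Choose a linear form $e^*$ of valuation zero on the lift of $V_t$ with $e^*(e)=1$. The idempotent $e\otimes e^*$ lies in $(A_t\otimes\BB^+)_{\geq0}$, so the corresponding block decomposition preserves $\hh^m$. In block form,
\[
g=\begin{pmatrix}a&b\\c&d\end{pmatrix}
=\begin{pmatrix}1&bd^{-1}\\0&1\end{pmatrix}\begin{pmatrix}a-bd^{-1}c&0\\c&d\end{pmatrix}.
\]
The blocks $c$ and $d$ have no pole, and neither does $a-bd^{-1}c=\det g/\det d$. This gives the representative. These representatives multiply by adding the forms $\varphi$, which gives uniqueness. Their images under $\pr_i$ are unipotent.
\end{proof}

\begin{prop}\label{prop:class}
For the norm $y(x)$, we have $\cU_x=x\cdot Z_{\lambda(x)}(\HH_0)$.
\end{prop}
\begin{proof}
Write $\lambda=\lambda(x)=\langle e\rangle$. The map $x'\mapsto x^{-1}x'$ identifies $M$ with the space of $u\in A\otimes\BB_e$ with pole along $\lambda$ and $\det u\in K^\times$. Both sides of the asserted equality are open, so we compare geometric points.

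The space $H^0(\mathcal E)$ is the universal cover of a one-dimensional formal module, a perfectoid open disc with coordinate $T$. Addition on it is $T_1+T_2$ up to smaller terms. An element $d\in D^\times$ preserves the leading term of $T$ at a nonzero point if and only if $d\in U_D^1$.

\emph{Step 1.} We show that $x'\in xZ_\lambda(\HH_0)$ if and only if $T(x'w)$ and $T(xw)$ have the same leading term for all $w\in V\setminus0$. The map $x^{-1}$ identifies $H^0(\mathcal E)$ with $\mathbb S=\{s\in V\otimes\UU\mid\res s\in\lambda\}$. It sends $xw$ to $w$ and $x'w-xw$ to $(x^{-1}x'-1)w$. So it suffices to show that $v$ is a strictly decreasing function of $|T|$ on $\mathbb S$.

The subgroup $\mathbb S_{\geq a}$ is a $V_{\geq a}$-torsor over the disc $\lambda_{\geq a}$. A nontrivial character of $V_{\geq a}$ is $\psi\circ w^*$ for some $w^*\in V^*$ with $v(w^*)\leq-a$. By the definition of the norm, $v(w^*(e))=v(w^*)$. Hence $w^*$ identifies $\lambda_{\geq a}$ with a disc containing $\OO_{\geq0}$, and the corresponding local system is nontrivial by Lemma~\ref{lem:strict} (iii). Thus $\mathbb S_{\geq a}$ is connected.

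It therefore contains the Gauss point of the smallest closed disc $\{|T|\leq\varrho\}$ containing it. Every point of that disc is a difference of two geometric points lying over the Gauss point, so $\mathbb S_{\geq a}$ is the whole disc. Hence $v$ depends only on $|T|$. The coordinate maps $\mathbb S\to\UU$ are power series in $T^{1/p^\infty}$ without constant term. Evaluating at Gauss points and using Lemma~\ref{lem:strict} (i), we see that $v$ is strictly decreasing.

\emph{Step 2.} We show that $\cU_x\subset xZ_\lambda(\HH_0)$. For $w\in V\setminus0$, consider the invertible function $f(x')=(T(x'w)/T(xw))^\sharp$ on $\cU_x$. Its leading term is $U_D^1$-invariant, and we must show that it equals $1$. We may restrict to a one-dimensional open disc in $\Delta_x$ through $\lambda$.

At a Berkovich point $z$ of this disc, the leading term of $f$ is Galois invariant. So some $p$-power of it is the leading term of a rational function $g$. (Represent it by a separable element, of degree $p^jj'$ with $p\nmid j'$, and take the $p^j$-th elementary symmetric function of the conjugates.) The inequality $|f^{p^j}/g-1|<1$ persists near $z$. Thus $\log|f|$ is harmonic on the open disc, hence zero.

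At a point of type 2, the reduction of $g$ then has no zeros or poles on $\PP^1$, so it is constant. At the other points, the residue field of the completed residue field is that of $C$. In either case the leading term of $f$ equals a constant near $z$. Since the disc is connected, this constant is $1$.

\emph{Step 3.} Let $u\in Z_\lambda(\HH_0)$. By Lemma~\ref{lem:coord} with $t=0$, we have $u=(1+e\otimes\varphi/\xi)k$ with $k\in\HH_0(\BB^+)$. The first factor preserves the lattice $x^{-1}\mathcal E$ at $\infty$, so $\lambda(xu)=k^{-1}\lambda\in\Delta_x$. Hence $xu=dx'$ with $d\in D^\times$ and $x'\in\cU_x$. Steps 1 and 2 give $d\in U_D^1$.
\end{proof}

\section{\'Etale cohomology of the residue classes}\label{sec:coh}
In this section the coefficient ring is $\overline\F_l$, and we ignore Tate twists. The vanishing statements extend to any $\Lambda$ by d\'evissage.

\subsection{Vanishing}
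\begin{lem}\label{lem:van}
Let $\LL$ be a local system on a space $Y$. We have $\RG_c(Y,\LL)=0$ in each of the following cases.
\begin{enumerate}
\item There is a family $a\colon S\times Y\to Y$ of automorphisms, with $S$ proper and $S(C)\neq\emptyset$, such that $\RG(S\times\{z\},a^*\LL)=0$ for every geometric point $z$ of $Y$.
\item $Y$ is a smooth rigid space, and the diagonal has an open neighbourhood $U\subset Y\times Y$ such that $\RG_c(U_z,\LL)=0$ for every geometric fibre $U_z$ of the first projection.
\end{enumerate}
\end{lem}
\begin{proof}
In (i), $\RG_c(S\times Y,a^*\LL)$ vanishes by base change and is isomorphic to $\RG(S)\otimes\RG_c(Y,\LL)$. In (ii), $\RG_c(U,p_2^*\LL)$ vanishes by base change. Since $p_2$ is smooth, so does $\RG_c(U,p_2^!\LL)$. The diagonal section makes $\LL$ a direct summand of $Rp_{2!}p_2^!\LL$.
\end{proof}

Let $\Delta$ be a residue disc meeting $\PP(V_t)$, for any embedding of $E$. We use the norm attached to $\Delta$ and put $\Delta_E=\Delta\cap\PP(V_t)$. A line $\lambda\in\Delta$ has a generator $e=e_t+e^1+\dots+e^t$ with $e_t\in V_t$, $e^i\in V^i$ and $v(e_t)=0<v(e^i)$. Let $\mathcal T\subset\Delta$ be the closed tube defined by $v(e^i)\geq r_i/2$ for all $i$. It is the product of $\Delta_E$ and a closed polydisc.

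\begin{prop}\label{prop:line}
Let $\lambda=\langle e\rangle\in\Delta$.
\begin{enumerate}
\item If $\lambda\notin\mathcal T$, then $\RG_c(Z_\lambda(\HH))[\theta]=0$.
\item If $\lambda\in\mathcal T$, then $Z_\lambda(\HH)/H$ is an open polydisc of dimension $n-1$, and $\delta_i$ maps $Z_\lambda(\HH)$ to the image of $U^1_{E_i}$. Thus $\tilde\theta=\prod\phi_i\circ\delta_i$ is a locally constant function which trivializes $\LL_\theta$.
\item Let $0<\mu<r_t$ and $c\in(A_t)_{\geq-\mu}$. If the image of $ce$ in $V_C/\lambda$ has valuation $-\mu$, then $\RG_c(Z_\lambda(\HH^{\mu^-}))[\theta\psi_c]=0$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $m=0$ and $c=0$ in (i) and (ii), and $m=\mu^-$ in (iii). Put $\omega=\theta\psi_c$.

We begin with a criterion. Suppose that $\lambda\subset V_j$, that $\HH_j^{m'}\subset\HH^m$, and that $\omega=\theta_j\psi_b$ on $H_j^{m'}$, where $b\in A_j$ satisfies $v(b)\geq-2m'$ and $v(b)>-r_j$. We claim that the $\omega$-isotypic cohomology vanishes if $be$ has valuation $<-m'$ in $V_C/\lambda$. Choose $\varphi\in V_j^*$ with $\varphi(e)=0$, $\varphi(be)=1$ and $v(\varphi)>m'$. Lift $e$ and $\varphi$ to $\BB^+$, keeping $\varphi(e)=0$. For $z\in\mathbb D$, left multiplication by $1+[z]e\otimes\varphi/\xi$ is an automorphism of \eqref{eq:Y}. By \eqref{eq:mult}, applied to $\Theta$ and to its first $j$ steps, it multiplies $\LL_\omega$ by $\LL_\psi([z]/\xi)$. The claim follows from Lemmas~\ref{lem:strict} (iii) and~\ref{lem:van} (i).

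We now remove the components $e^1,e^2,\dots$ in turn. Suppose that $e=e_i+e^i$ with $e_i\in V_i$. Assume first that $v(e^i)<s_i$, and put $b=b_i+c$. For a scalar $\gamma$ with the same leading term as the eigenvalue of $\beta_i$ on $V_i$, we have $v((b-\gamma)e^i)=v(e^i)-r_i$. For any other $\gamma$, we have $v((b-\gamma)e_i)\leq-r_i$. So $be$ has valuation $<s_i-r_i=-a_i$ in $V_C/\lambda$. By \eqref{eq:lin}, the criterion applies with $(j,m')=(i-1,a_i)$.

If instead $v(e^i)\geq s_i$, choose $e^*\in V_i^*$ with $v(e^*)=0$ and $e^*(e_i)=1$. Then $1+e^i\otimes e^*$ sends $e_i$ to $e$. By Lemma~\ref{lem:norm}, conjugation by a lift of it identifies the spaces \eqref{eq:Y} for $\langle e_i\rangle$ and $\langle e\rangle$, and preserves $\delta$. So we may replace $e$ by $e_i$.

In (i), the first case must occur at some step. In (ii), we arrive at $\lambda\subset V_t$, where Lemma~\ref{lem:coord} gives the polydisc and shows that $\delta(u)\in\mathbf T(\BB^+)\cap\mathbf T(\BB_e)=\mathbf T(K)$. In (iii), the hypothesis does not depend on $\lambda\in\Delta$. If we arrive at $\lambda\subset V_t$, the criterion applies with $(j,m',b)=(t,m,c)$.
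\end{proof}

\subsection{The representations which occur}
\begin{prop}\label{prop:occur}
Let $x$ be a geometric point of $M$, put $y=y(x)$, and let $\sigma$ be an irreducible representation of $P_y$ occurring in $H^*_c(\cU_x)$.
\begin{enumerate}
\item If $\cJ(\cInd_{P_y}^G\sigma)\neq0$, there are $g\in G$ and an embedding $\tau$ of $E$ such that $g\Delta_x$ meets $\PP(V_\tau)$ and ${}^g\sigma\cong\eta_{gy}$. The double coset $G_EgP_y$ and the embedding $\tau$ are unique.
\item If $p\nmid n$, there is a tame datum such that $\Delta_x$ meets $\Omega_E$ and $\sigma\cong\eta_y$.
\end{enumerate}
\end{prop}
\begin{proof}
We consider the following condition on a datum with $i$ steps. It holds for $i=0$.
\begin{itemize}
\item[$(*_i)$] $\Delta_x$ contains an eigenline $\langle e\rangle$ for an embedding $\tau$ of $E_i$, and $\sigma$ contains $\theta_i|_{H_i^m}$ for some $0\leq m<r_i$.
\end{itemize}
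Assume $(*_i)$ with $m$ minimal. If $m=0$, then $\sigma$ is the representation $\eta_y$ of this datum.

Suppose $m>0$. By Lemma~\ref{lem:next}, $\sigma$ contains $\theta_i\psi_c|_{H_i^{m^-}}$ with $c\in A_i$ and $v(c)=-m$. We apply Lemma~\ref{lem:van} (ii) to $\cU_x/H_i^{m^-}$ and to the neighbourhood $x'^{-1}x''\in\HH_i^{m^-}(\BB_e)$ of the diagonal. Since $\sigma$ occurs, the hypothesis of Proposition~\ref{prop:line} (iii) must fail. Thus $v(ce-\gamma e)>-m$ for some $\gamma\in C$. Evaluation at $e$ embeds $\gr V^*$ in $\gr C$, and turns the leading term $\bar c$ into multiplication by the class of $\gamma$ in degree $-m$. Hence $v(\gamma)=-m$, and $(\gr E_i)[\bar c]\cong(\gr E_i)[\bar\gamma]$ is a graded field acting on $\gr V^*$. Its degree over $\gr K$ divides $n$.

Suppose that we have a further step $(E_{i+1},\phi_{i+1},\beta_{i+1})$ such that $\tau'\beta_{i+1}$ has leading term $\bar\gamma$ for an extension $\tau'$ of $\tau$. Since the conjugates of $\beta_{i+1}$ over $E_i$ have distinct leading terms, the graded field above is $\gr E_{i+1}$. Lifting a homogeneous basis of $\gr V^*$ over it, we extend the $E_i$-structure on $V$ to an $E_{i+1}$-structure such that $y\in\sB_{E_{i+1}}$ and $v(\beta_{i+1}-c)>-m$. The components of $e$ outside the $\tau'$-eigenspace then have positive valuation. By \eqref{eq:lin}, $(*_{i+1})$ holds for this structure.

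If $p\nmid n$, we may take $\gamma$ to be a root of unity of order prime to $p$ times a power of $\varpi^{1/n}$. Then $E_{i+1}=E_i(\gamma)$ and $\beta_{i+1}=\gamma$, with any suitable $\phi_{i+1}$, give such a step. The numbers $r_i\in\frac1n\mathbb Z$ decrease, so the process ends. This proves (ii).

For (i), we use the given datum and prove $(*_i)$ by induction, translating $x$ by $G$ as needed. Put $r_{t+1}=0$ and $\beta_{t+1}=0$. Assume $(*_i)$ with $m$ minimal, and suppose that $\mu=\max(m,r_{i+1})>0$. Let $c$ be as above if $m=\mu$, and put $c=0$ otherwise. By hypothesis, $\cInd\sigma$ contains $(H_{y'},\theta)$ for some $y'$. So some $g$ intertwines $\theta_i\psi_c$ on $H_{i,y}^{\mu^-}$ with $\theta_i\psi_{\beta_{i+1}}$ on $H_{i,y'}^{\mu^-}$. The factors $\psi_c$ and $\psi_{\beta_{i+1}}$ are trivial on the subgroups of level $\mu$. Lemma~\ref{lem:int} therefore gives $g=sg's'$ with $s\in S^\mu_y$, $g'\in G_{E_i}$ and $s'\in S^\mu_{y'}$, where these groups are formed for the first $i$ steps.

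We now restrict the two characters to the subgroups $1+(A_i)_{\geq\mu}$ at $y$ and $y'$. The groups $S^\mu$ normalize $H_i^{\mu^-}$ and do not change these restrictions. Indeed, a generator $1+X$ with $X\in A^j$ fixes the character if $r_j\geq2\mu$, by Lemma~\ref{lem:norm}. If $r_j<2\mu$, it multiplies the character by $\psi_{[\beta_j,X]}$, as in Lemma~\ref{lem:next}, and $[\beta_j,X]$ is orthogonal to $A_i$. Thus $g'$ intertwines the restrictions. By duality, there is an element
\[
z\in\bigl(c+(A_i)_{y,>-\mu}\bigr)\cap g'\bigl(\beta_{i+1}+(A_i)_{y',>-\mu}\bigr)g'^{-1}.
\]
We compare the leading terms of the eigenvalues of $z$ on the $\tau$-eigenspace. This shows that $i<t$, that $m=r_{i+1}$, and that $\bar\gamma$ is the leading term of some $\tau'\beta_{i+1}$. The $E_{i+1}$-structure constructed above is $G_{E_i}$-conjugate to the given one, so a translate of $x$ satisfies $(*_{i+1})$. For $i=t$ we conclude that $m=0$, which proves existence.

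If $g$ and $g'$ both work, then $g'g^{-1}\in P_{g'y}G_EP_{gy}$ by Proposition~\ref{prop:eta} (ii), so $g'\in G_EgP_y$. A residue disc meets at most one of the spaces $\PP(V_\tau)$, which gives the uniqueness of $\tau$.
\end{proof}

\subsection{Multiplicity one}
Let $x$ be a geometric point of $M_E$. Write $\cU=\cU_x$, $\Delta=\Delta_x$, $P=P_{y(x)}$, $\eta=\eta_{y(x)}$ and $N=n+n'-2$. Let $\Delta^\epsilon\subset\Delta$ be the closed polydisc $v(e'-e)\geq\epsilon$ around $\lambda(x)$. We take $\epsilon>0$ so small that $\Delta^\epsilon$ is $P$-stable and $\epsilon\leq r_t/2$. For $\Delta'=\Delta$ or $\Delta^\epsilon$, put
\[
\cZ_i=\{(\lambda,u)\mid\lambda\in\Delta',\ u\in Z_\lambda(\HH_i)\}.
\]
The group $H_i$ acts on $\cZ_i$ on the left by $(\lambda,u)\mapsto(h\lambda,hu)$ and on the right by $(\lambda,u)\mapsto(\lambda,uh)$. Isotypic parts refer to the right action. By Proposition~\ref{prop:class}, the map $(x',x'')\mapsto(\lambda(x'),x'^{-1}x'')$ gives
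\begin{equation}\label{eq:Z0}
(\cU|_{\Delta'}\times\cU)/U_D^1\cong\cZ_0.
\end{equation}

\begin{prop}\label{prop:mackey}
\begin{enumerate}
\item The open immersion $P\times^H\cZ_t\to\cZ_0$ induces an isomorphism on $\RG_c(-)[\theta]$.
\item $H^*_c(\cZ_t)[\theta]$ is a line, on which the left action is by $\theta^{-1}$. For $\Delta'=\Delta$, it lies in degree $2N$, and restriction to $\lambda\in\Delta_E$ is an isomorphism on it. For $\Delta'=\Delta^\epsilon$, it lies in degree $2n-2$, and the restriction maps for varying $\epsilon$ are isomorphisms.
\end{enumerate}
\end{prop}
\begin{proof}
By Proposition~\ref{prop:line}, the direct image with compact supports of $\LL_\theta$ along $\cZ_t/H\to\Delta'$ is the constant sheaf on $\mathcal T\cap\Delta'$, placed in degree $2n-2$. Since $\tilde\theta(huh')=\theta(h)\tilde\theta(u)\theta(h')$, this proves (ii).

For (i), it suffices to show that the complement $\cZ'$ of $H_{i-1}\times^{H_i}\cZ_i$ in $\cZ_{i-1}$ has no $\theta$-isotypic cohomology. Put $r=r_i$, $b=b_i$ and $\mathbf Q=\HH_{i-1}^{r/2}\subset\HH$. We show that $\LL_\theta$ has no compactly supported cohomology on $Y=\cZ'/\mathbf Q(K)$.

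By Lemma~\ref{lem:fact} for $\mathbf Q$, we may represent points of $Y$ by pairs $(\lambda,g\mathbf Q(\BB^+))$. Here $g$ has its pole along $\lambda$ and lies in $u\mathbf Q(\BB)$ for some $u\in\HH_{i-1}(\BB_e)$ outside $H_{i-1}\HH_i(\BB_e)$. Let $k=1+X$ with $X\in(A_{i-1}\otimes\BB^+)_{\geq r/2}$. Since $g^{-1}kgk^{-1}\in\mathbf Q(\BB)$, the rule
\[
(\lambda,g)\longmapsto(k\lambda,kgk^{-1})
\]
defines an automorphism of $Y$. As $g$ and $g^{-1}$ have simple poles, it depends only on $X$ modulo $\xi^2$. We obtain a family of automorphisms parametrized by the proper space $S=(A_{i-1}\otimes\BB^+)_{\geq r/2}/\xi^2$.

Fix a geometric point $(\lambda,u)$ of $\cZ'$. The maps $\delta_1,\dots,\delta_{i-1}$ kill the commutator $u^{-1}kuk^{-1}$, and this commutator is congruent to $1+u^{-1}Xu-X$ modulo valuation $>r$. By \eqref{eq:lin} and \eqref{eq:mult}, the pullback of $\LL_\theta$ to $S$ is
\[
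\LL_\psi(\tr wX),\qquad w=\pr_{i-1}(ubu^{-1}).
\]
By Lemma~\ref{lem:van} (i), it remains to show that this sheaf has no cohomology.

We claim that $w\notin A_{i-1}\otimes\BB^++(A_{i-1}\otimes\BB)_{>-r/2}$. Otherwise, by Lemma~\ref{lem:strict} (ii), $w$ is congruent modulo valuation $>-r/2$ to a constant $b'\in A_{i-1}$. The components of $u^{\pm1}$ outside $A_{i-1}$ have valuation $>r/2$. Hence
\[
v(ub-b'u)>-r/2,\qquad v(b'-b)>-r.
\]
By Lemma~\ref{lem:conj}, after multiplying $u$ on the left by an element of $P\cap G_{E_{i-1}}$, we may assume that $b'\in\beta_i+(A_i)_{>-r}$. Then \eqref{eq:ad} shows that the $A^i$-component of $u$ has valuation $>r/2$. Thus $u\in\HH_i(\BB_e)$, which contradicts the definition of $\cZ'$.

Write $w\equiv w_2/\xi^2+w_1/\xi$ modulo $A_{i-1}\otimes\BB^+$, where each $w_j$ has the same valuation as its value at $\infty$. By the claim, $a=\min(v(w_1),v(w_2))\leq-r/2$. Take the largest $j$ with $v(w_j)=a$. Choose $X_1\in A_{i-1}\otimes\BB^+$ with $v(X_1)=-a$ and $\tr(w_jX_1)(\infty)=1$, and put $X_0=\xi^{j-1}X_1$. Then $\tr wX_0\equiv1/\xi$ modulo $\BB^++\BB_{>0}$. Translation of $S$ by $[z]X_0$, for $z\in\mathbb D$, therefore multiplies our sheaf by $\LL_\psi([z]/\xi)$. Lemmas~\ref{lem:strict} (iii) and~\ref{lem:van} (i) give the required vanishing.
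\end{proof}

Let $\Theta^{-1}$ be the datum given by the $\phi_i^{-1}$ and the $-\beta_i$. Its representation of $P$ is $\eta^\vee$.

\begin{prop}\label{prop:one}
There are an irreducible representation $\rho_x$ of $U_D^1$ and an integer $d=d_x(\Theta)$ such that
\[
\RG_c(\cU)[\eta]=\RG_c(\cU)[\rho_x]\cong(\eta\boxtimes\rho_x)[-d].
\]
Moreover, $d_x(\Theta)+d_x(\Theta^{-1})=2N$.
\end{prop}
\begin{proof}
Write $\Hom_P(\eta,\RG_c(\cU))=\bigoplus_\alpha\rho_\alpha[-d_\alpha]$ with $\rho_\alpha$ irreducible. Let $\mathcal V_\alpha$ be the local system on $\Delta$ attached to $\rho_\alpha$, so that $\RG_c(\Delta,\mathcal V_\alpha^\vee)=\Hom_{U_D^1}(\rho_\alpha,\RG_c(\cU))$. Apply the K\"unneth formula to \eqref{eq:Z0}, and cancel the multiplicity of $\eta$ in $\Ind_H^P\theta$. Proposition~\ref{prop:mackey} gives
\[
\bigoplus_\alpha\RG(\Delta^\epsilon,\mathcal V_\alpha)[-d_\alpha]\cong\eta^\vee[2-2n],\qquad
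\bigoplus_\alpha\RG_c(\Delta,\mathcal V_\alpha)[-d_\alpha]\cong\eta^\vee[-2N].
\]
In the first sum, exactly one $\alpha$ contributes, and it does not depend on $\epsilon$. On the other hand, $\RG_c(\Delta,\mathcal V_\alpha^\vee)\neq0$ for every $\alpha$. By Poincar\'e duality,
\[
R\varprojlim_\epsilon\RG(\Delta^\epsilon,\mathcal V_\alpha)=\RG(\Delta,\mathcal V_\alpha)\neq0.
\]
So there is only one index $\alpha$. Duality then gives $\RG_c(\Delta,\mathcal V_\alpha^\vee)\cong\eta[-d_\alpha]$, which proves the first assertion. The second sum shows that $\eta^\vee$ occurs in degree $2N-d_\alpha$.
\end{proof}

\section{Proof of the main theorem}\label{sec:prf}
By Proposition~\ref{prop:class}, the relation $\sim$ defines an open subspace $\mathsf R\subset\Sigma\times\Sigma$. Its projections are smooth, and their fibres are open polydiscs. Let $\cF$ be the direct image with compact supports of $\Lambda$ along the first projection of $\{(x,x')\in\Sigma\times M\mid x\sim x'\}$. Then
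\begin{equation}\label{eq:F}
\cF_x=\RG_c(\cU_x,\Lambda),\qquad\RG_c(M,\Lambda)\cong\RG_c(\Sigma,\cF)(n-1)[2n-2].
\end{equation}
The complex $\cF$ is equivariant and has a descent datum along $\mathsf R$. For any $G$-equivariant sheaf with such a datum, $P_{y(x)}$ acts on the stalk at $x$.

\subsection{Variation along the smaller tower}
\begin{prop}\label{prop:const}
The integer $d=d_x(\Theta)$ and the representation $\rho=\rho_x$ do not depend on $x\in M_E$. There is a representation $\kappa'$ of $D_E^\times U_D^1\times W_E$ over $\Lambda$, extending $\rho$, with an isomorphism
\[
\cF[\rho]|_{\Sigma_E}\cong y^*\cW\otimes\kappa'[-d].
\]
It is equivariant for $G_E\times D_E^\times U_D^1\times W_E$, and is compatible with descent along $\mathsf R$, with the actions of the $P_y$ on stalks, and with change of $\Lambda$.
\end{prop}
\begin{proof}
First let $\Lambda=\overline\F_l$. Fix a geometric point $x_0$ of $\Sigma_E$ and put $y_0=y(x_0)$. We work in a neighbourhood on which $y=y(x)$ satisfies $y_0\leq y$ and $H_{y_0}\subset H_y$. Put $\cN=\Hom_{P_{y_0}}(\cW_{y_0},\cF)$.

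Suppose that $\sigma$ occurs in $H^*_c(\cU_x)$ and contains $\eta_{y_0}$. Proposition~\ref{prop:occur} (i) gives ${}^g\sigma\cong\eta_{gy}$ for some $g$. Then $g\in P_{gy}G_EP_{y_0}$ by Proposition~\ref{prop:eta} (ii), so $\sigma\cong\eta_y$. Therefore
\begin{equation}\label{eq:N}
\cN_x=\Hom_{P_y}(\cW_y,\cF_x)\cong\rho_x[-d_x].
\end{equation}

We show that $\cN$ is locally constant. As $x$ varies, the spaces $\cZ_t$ for $\Delta'=\Delta_x$ form an open subspace of the family \eqref{eq:Z0}. Let $\cA$ be the part of its $2N$-th direct image with compact supports on which $H_{y_0}\times H_{y_0}$ acts by $\theta^{-1}\boxtimes\theta$. There are two maps of sheaves
\[
\alpha\colon\cA\to\mathcal H^{2N}\bigl(\cF[\theta^{-1}|_{H_{y_0}}]\otimes\cF[\theta|_{H_{y_0}}]\bigr),\qquad \mathrm{Tr}\colon\cA\to\Lambda(-N).
\]
The first comes from the open immersion. For the second, we restrict to $\lambda\in\Delta_E$, where the quotient of the family by $H_{y_0}$ is cohomologically smooth of relative dimension $N$. There we trivialize $\LL_\theta$ by $\tilde\theta$, whose formula does not involve $y$, and take the trace.

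By Proposition~\ref{prop:mackey}, both maps are injective on the line in $\cA_x$ on which the whole of $H_y$ acts on the right by $\theta$. The map $\mathrm{Tr}$ factors through the projection to this line. Hence $\mathrm{Tr}(a)\neq0$ implies $\alpha(a)\neq0$, at every point.

Choose a section $a$ of $\cA$ on an \'etale neighbourhood of $x_0$ such that $\mathrm{Tr}(a)$ is nowhere zero. After shrinking, the identity of $\cN_{x_0}$ extends to a $U_D^1$-equivariant map $f$ from the constant sheaf $\rho_{x_0}$ to $\mathcal H^{d_{x_0}}(\cN)$. The complex $\cF[\theta|_{H_{y_0}}]$ is a finite sum of copies of $\cN$. After shrinking again, $\alpha(a)$ is a finite sum of products whose second factors lie in the image of $f$, since this holds at $x_0$. So $f$ is nowhere zero. By \eqref{eq:N} and irreducibility, $d_x=d_{x_0}$ and $f$ is an isomorphism.

Since $M_E/G_E=\PP^{n'-1}$ is connected, $d$ and $\rho$ are constant. For general $\Lambda$, Nakayama's lemma shows that $\cN$ is a local system of free $\Lambda$-modules in degree $d$. By \eqref{eq:N}, these local systems glue to an equivariant local system $\mathcal G$ on $\Sigma_E$, with $\cF[\rho]|_{\Sigma_E}\cong y^*\cW\otimes\mathcal G[-d]$. It has a descent datum along $\mathsf R$, and $P_{E,y}$ acts trivially on its stalks.

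The pullback of $\mathcal G$ to $M_E$ descends to $\PP^{n'-1}$. There it has finite monodromy, because $\PP^{n'-1}$ is quasi-compact and $\Lambda$ is a union of finite rings. Hence it is constant. We let $\kappa'$ be its fibre.

On a residue class $\cU_x\cap M_E$, we now have two $P_{E,y}$-invariant trivializations of $\mathcal G$: the one just obtained, and the one given by the descent datum. By Proposition~\ref{prop:class} and Lemma~\ref{lem:coord} for the field $E$, the quotient $(\cU_x\cap M_E)/P_{E,y}$ is connected. So the two trivializations differ by a constant. Thus the first is compatible with descent along $\mathsf R$, and in particular is defined on $\Sigma_E$. The actions of $D_E^\times U_D^1$ and $W_E$ on $\mathcal G$ now make $\kappa'$ the required representation.
\end{proof}

The representations $\kappa'$ for varying $\Lambda$ come from one representation over $\oo$. By Schur's lemma, we can write $\kappa'(n'-1)=\kappa\boxtimes\chi$. The character $\chi$ is continuous, hence smooth by local class field theory.

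\subsection{Passage to the tower}
We write $(-)_{hG}$ for derived coinvariants of smooth representations.

\begin{lem}\label{lem:hom}
Let $\cA$ be a bounded $G$-equivariant complex on $\Sigma$ whose cohomology sheaves have equivariant descent data along $\mathsf R$. If $H^*(\cA_x)^{P_{y(x)}}=0$ for all $x$, then $\RG_c(\Sigma,\cA)_{hG}=0$.
\end{lem}
\begin{proof}
We stratify $\Sigma$ by the finitely many $G$-orbits of facets in $\sB$. By Shapiro's lemma, it suffices to show that $\RG_c(\Sigma_{\mathfrak f},\cA)^{P_{\mathfrak f}}=0$ for the inverse image $\Sigma_{\mathfrak f}$ of each facet $\mathfrak f$. Let $P_{\mathfrak f}$ act on $\mathsf R|_{\Sigma_{\mathfrak f}}$ through the second coordinate. Up to shift and twist, the complex in question is $\RG_c(\Sigma_{\mathfrak f},(Rp_{1!}p_2^*\cA)^{P_{\mathfrak f}})$. The stalks of the coefficient complex vanish by hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
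Put $\cK=\cJ(C_c^\infty(G,\Lambda))$, a smooth representation of $G_E\times G$. Since $\cJ$ is exact and commutes with colimits, a choice of Haar measure gives
\[
\cJ\RG_c(\Sigma,\cF)\cong\RG_c(\Sigma,\cK\otimes\cF)_{hG},\qquad(\cK\otimes\sigma)_{P_y}\cong\cJ(\cInd_{P_y}^G\sigma).
\]
We transform the right-hand side of the first formula in three steps.

\emph{Step 1.} Let $\Sigma_1\subset\Sigma$ be the open union of the classes meeting $G\Sigma_E$. Let $\cF_1$ be the extension by zero of $\cF[\rho]|_{\Sigma_1}$. It is equivariant for $G\times D_E^\times U_D^1\times W_E$. The sum of its finitely many translates gives an equivariant map $\Ind\cF_1\to\cF$.

By Proposition~\ref{prop:one}, the stalk at $x$ of a translate is either zero or the whole $\sigma$-isotypic part of $\cF_x$ for a single $\sigma$. We claim that each $\sigma$ occurring at $x$ with $\cJ(\cInd\sigma)\neq0$ arises from exactly one translate. Take $g$ and $\tau$ as in Proposition~\ref{prop:occur} (i). The embedding $\tau$ determines the coset in $W_K/W_E$, and we may assume that $\tau$ is the inclusion. The space $\Sigma|_{\Omega_E}$ is the disjoint union of the translates of $\Sigma_E$ by $D^\times/D_E^\times U_D^1$. The class of $gx$ meets it in a connected set, hence meets exactly one of these translates. That translate depends only on $G_EgP_y$. This proves the claim.

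Lemma~\ref{lem:hom}, applied to the cone tensored with $\cK$, now gives
\[
\cJ\RG_c(\Sigma,\cF)\cong\Ind\RG_c(\Sigma_1,\cK\otimes\cF_1)_{hG}.
\]
Let $\cA$ be the quotient of the sheaf $\cK\otimes\mathcal H^d(\cF_1)$ by the sections $(h-1)s$, where $h\in G$ and $s$ is a local section over the open set on which $h\in P_{y(x)}$. Its stalks are the $P_{y(x)}$-coinvariants. By Lemma~\ref{lem:hom}, we may replace $\cK\otimes\cF_1$ by $\cA[-d]$.

\emph{Step 2.} We show that
\begin{equation}\label{eq:comp}
\RG_c(\Sigma_1,\cA)_{hG}(n-1)[2n-2]\cong\RG_c(\Sigma_E,\cA)_{hG_E}(n'-1)[2n'-2].
\end{equation}
Consider the correspondence
\[
X=\{([g,s],x)\in(G\times^{G_E}\Sigma_E)\times\Sigma_1\mid gs\sim x\}.
\]
The two pullbacks of $\cA$ to $X$ agree. The first projection is smooth, and its fibres are open polydiscs of dimension $n-1$. By Shapiro's lemma,
\[
\RG_c(X,\cA)_{hG}(n-1)[2n-2]\cong\RG_c(\Sigma_E,\cA)_{hG_E}.
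\]
The second projection $b$ factors through a smooth map $X\to G/G_E\times\Sigma_1$ of relative dimension $n'-1$. The trace map, followed by integration for an invariant measure on $G/G_E$, gives
\[
Rb_!b^*\cA(n'-1)[2n'-2]\longrightarrow\cA.
\]
By the uniqueness in Proposition~\ref{prop:occur} (i), the fibre of $b$ over $x\in\Sigma_E$ is $P_y\times^{P_{E,y}}\Delta_E$. So on the stalk at $x$, this map is the integration map $C^\infty(P_y/P_{E,y},\Lambda)\otimes\cA_x\to\cA_x$. We normalize the measure so that these cosets spaces have volume a power of $p$. As $P_y$ acts trivially on $\cA_x$, the map is an isomorphism on $P_y$-invariants. Lemma~\ref{lem:hom} gives \eqref{eq:comp}.

\emph{Step 3.} By Propositions~\ref{prop:const} and~\ref{prop:J},
\[
\cA|_{\Sigma_E}\cong y^*\cJ(\cP)\otimes\kappa'\cong y^*\cP^0\otimes\kappa'.
\]
The sheaf $y^*\cP^0\otimes\Lambda$ is the quotient of the constant sheaf $C_c^\infty(G_E,\Lambda)$ whose stalks are the $P_{E,y}$-coinvariants. Lemma~\ref{lem:hom} for the field $E$ therefore gives
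\[
\RG_c(\Sigma_E,\cA)_{hG_E}\cong\bigl(C_c^\infty(G_E,\Lambda)\otimes\kappa'\otimes\RG_c(\Sigma_E,\Lambda)\bigr)_{hG_E}\cong\kappa'\otimes\RG_c(\Sigma_E,\Lambda).
\]
Combining the three steps with \eqref{eq:F}, we obtain
\begin{equation}\label{eq:final}
\cJ\RG_c(M,\Lambda)\cong\Ind\bigl((\kappa\boxtimes\chi)\otimes\RG_c(\Sigma_E,\Lambda)\bigr)[2n'-2-d].
\end{equation}
All the maps used are equivariant and compatible with change of $\Lambda$.

It remains to compute $d$. The Lubin-Tate spaces are disjoint unions of smooth Stein spaces, so $H^i_c(M,\overline\F_l)=0$ for $i<n-1$, by \cite[\S6]{Ber} and duality. On the other hand, $H_c^{n'-1}(\Omega_E,\overline\F_l)\neq0$ by \cite{SS}. As $\Sigma_E$ is a union of finite Galois coverings of $\Omega_E$, the Hochschild-Serre spectral sequence shows that $H^i_c(\Sigma_E,\overline\F_l)\neq0$ for some $i\leq n'-1$. Then \eqref{eq:final} forces $d\geq n+n'-2$. The same bound holds for $\Theta^{-1}$, so Proposition~\ref{prop:one} gives $d=n+n'-2$. This proves (ii), and (i) follows from Propositions~\ref{prop:one} and~\ref{prop:const}.

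Suppose finally that $p\nmid n$. The first assertion of (iii) is Proposition~\ref{prop:occur} (ii). For the second, we replace $\cK$ by the component of $C_c^\infty(G,\Lambda)$ outside all the factors $\Rep^\Theta(G)$. Every $\cInd\sigma$ which occurs lies in one of those factors. Lemma~\ref{lem:hom} then shows that the corresponding component of $\RG_c(\Sigma,\cF)$ vanishes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Since $\varpi$ acts trivially on $\cW$, taking derived coinvariants under $\varpi^{\mathbb Z}$ in Theorem~\ref{thm:main} (ii) gives (i) with coefficients $\Lambda$. At each finite level, the cohomology of the Lubin-Tate space modulo $\varpi^{\mathbb Z}$ with coefficients $\oo$ is finitely generated, and is the inverse limit of the cohomology with coefficients $\Lambda$; see \cite[\S2.5]{Str}. The same holds over $E$. By \eqref{eq:J}, we can therefore pass to the limit on the $P_{E,y}$-invariants, compatibly in $y$. A depth zero representation is the $H_0$ of the coefficient system of these invariants. This proves (i).

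For (ii), an unramified twist reduces us to the case where $\varpi$ acts trivially on $\pi$. Among representations trivial on $\varpi$, the irreducible supercuspidal ones are the simple projective objects. So $\pi_0$ is irreducible and supercuspidal by Proposition~\ref{prop:J}. Non-abelian Lubin-Tate theory \cite{Boy99,HT}, in the form recalled in \cite[Section 8.1]{Oni}, states that
\[
\Hom_G\bigl(\pi,H_c^{n-1}(M/\varpi^{\mathbb Z})\bigr)\cong\JL(\pi^\vee)\boxtimes\rec_K(\pi^\vee)\Bigl(\frac{1-n}2\Bigr).
\]
We apply $\Hom_{G_E}(\pi_0,-)$ to (i) in degree $n-1$, after extension of scalars, and use this formula over both $K$ and $E$. Comparing the two sides gives (ii).
\end{proof}

\end{document}
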